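\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Build}{\textsc{Build}}
\newcommand{\Select}{\textsc{Select}}
\newcommand{\nins}{n_{\mathrm{ins}}}
\newcommand{\ndel}{n_{\mathrm{del}}}
\newcommand{\nev}{n_{\mathrm{ev}}}

\title{Dynamic Geodesic Nearest Neighbor Searching\\ without Shallow Cuttings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We show how to maintain $n$ point sites in a simple polygon with $m$
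  vertices, under insertions and deletions, so that the site geodesically
  closest to a query point can be found in $O(\log n\log(n+m))$ worst-case
  time. An insertion takes $O(\log^2 n+\log n\log^2 m)$ and a deletion
  $O((\log^3 n+\log^2 n\log^2 m)\log\log n)$ expected amortized time, and the
  structure has size $O(n\log m+m)$. All four bounds improve on the best
  previous structure with polylogarithmic operations, which needs
  $O(\log^2 n\log^2 m)$ time per query and
  $O(\log^7 n\log m+\log^6 n\log^3 m)$ per deletion. Our main tool is an
  algorithm that picks at least half of any set of sites at random, in such a
  way that every fixed site has expected degree $O(\log\log n)$ in the Delaunay
  graph of the chosen sites. In the Euclidean plane the method gives linear
  space, $O(\log^2 n)$ query time, and expected amortized times of $O(\log n)$
  per insertion and $O(\log^2 n\log\log n)$ per deletion. The previous update
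  times there were $O(\log^2 n)$ and $O(\log^4 n)$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $P$ be a simple polygon with $m$ vertices. For $p,q\in P$, write $\pi(p,q)$
for the shortest path from $p$ to $q$ within $P$, and $d(p,q)$ for its length,
the \emph{geodesic distance}. We study the problem of storing a changing set
$S$ of $n$ point \emph{sites} in $P$. An update adds or removes one site, and a
query asks for a site $s\in S$ that minimizes $d(s,q)$ for a given point
$q\in P$. The polygon is fixed, the operations arrive online, and the answers
must be exact.

\paragraph{Motivation.}
Arge and Staals~\cite{as17} were led to this problem by a question about the
migration of species over land. In that application all updates are known
beforehand, and deletions are then no more expensive than insertions. This is
not the case when the answer to a query decides which site is removed next, as
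happens when clients are assigned one by one to the nearest free facility. For
such algorithms the online deletion time is the bottleneck, and it has remained
far larger than the cost of the other operations.

\paragraph{Related Work.}
In the Euclidean plane, Chan~\cite{chan10} gave the first structure with
polylogarithmic query and update times. After improvements by Kaplan et
al.~\cite{kaplan20} and Chan~\cite{chan20}, it answers queries in $O(\log^2 n)$
time, and has deterministic amortized insertion and deletion times of
$O(\log^2 n)$ and $O(\log^4 n)$. The same bounds hold, with expected update
times, for a large class of distance functions of constant
complexity~\cite{kaplan20,liu22}. Wang~\cite{wang26} announced faster deletions
at the price of slower queries, but has since reported an error that
invalidates that result. All these structures rest on hierarchies of shallow
cuttings.

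In a simple polygon, Arge and Staals~\cite{as17} obtained
$O(\sqrt n\log n\log^2 m)$ query time and $O(\sqrt n\log^3 m)$ update time with
$O(n\log m+m)$ space. Oh and Ahn~\cite{oa20} independently gave similar bounds.
Agarwal, Arge, and Staals~\cite{aas18} then constructed implicit shallow
cuttings for the geodesic distance and used them in Chan's framework. Their
structure has size $O(n\log^3 n\log m+m)$ and the running times in
Table~\ref{tab:results}. To our knowledge it is still the best exact solution
in which all operations take polylogarithmic time. Later work treats $k$
nearest neighbors~\cite{bs23} and approximate queries in polygons with
holes~\cite{lst26}. Very recently, Brewer and Wang~\cite{bw26} found a fast
construction of static implicit geodesic Voronoi diagrams, which also handles
additive weights. It yields a fully dynamic structure with a factor $\sqrt n$
in the query and deletion times, and an insertion-only structure with
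$O(\log n\log(n+m))$ query time and $O(\log^2 n+\log n\log^2 m)$ amortized
insertion time.

\begin{table}[tb]
  \centering
  \footnotesize
  \setlength{\tabcolsep}{4pt}
  \begin{tabular}{llll}
    \toprule
    & Query & Insertion & Deletion\\
    \midrule
    \multicolumn{4}{l}{\emph{Simple polygon}}\\
    \cite{as17} & $\sqrt n\log n\log^2 m$ & $\sqrt n\log^3 m$
      & $\sqrt n\log^3 m$\\
    \cite{bw26} & $\sqrt n\log(n+m)$ & $\log n+\log^2 m$
      & $\sqrt n(\log n+\log^2 m)$\\
    \cite{aas18} & $\log^2 n\log^2 m$ & $\log^5 n\log m+\log^4 n\log^3 m$
      & $\log^7 n\log m+\log^6 n\log^3 m$\\
    Theorem~\ref{thm:main} & $\log n\log(n+m)$ & $\log^2 n+\log n\log^2 m$
      & $(\log^3 n+\log^2 n\log^2 m)\log\log n$\\
    \midrule
    \multicolumn{4}{l}{\emph{Euclidean plane}}\\
    \cite{chan20} & $\log^2 n$ & $\log^2 n$ & $\log^4 n$\\
    Corollary~\ref{cor:euclid} & $\log^2 n$ & $\log n$
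      & $\log^2 n\log\log n$\\
    \bottomrule
  \end{tabular}
  \caption{Asymptotic running times of fully dynamic structures. Our update
    times, like those of~\cite{aas18}, are expected and amortized.}
  \label{tab:results}
\end{table}

\paragraph{Our Results.}
We give a fully dynamic structure of size $O(n\log m+m)$ whose query and
insertion times match those of the \emph{insertion-only} structure of Brewer
and Wang. A deletion costs a factor $O(\log n\log\log n)$ more than an
insertion (Theorem~\ref{thm:main}). This improves the space and all three
running times of~\cite{aas18}. The method also improves both update times in
the Euclidean plane, to $O(\log n)$ for insertions and $O(\log^2 n\log\log n)$
for deletions, with the same query time as before and linear space
(Corollary~\ref{cor:euclid}).

Answers are always correct, and the bounds on size and query time hold in the
worst case. The update times are expected and amortized, for any sequence of
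updates that does not depend on the random choices of the structure. When each
query has a unique nearest site, the answers reveal nothing about these
choices, so the updates may depend on earlier answers.

\paragraph{The Global Approach.}
We distribute the sites over $O(\log n)$ static Voronoi diagrams and leave
deleted sites in place. A deleted site can then hide the true answer to a
query, but only if that answer is a Delaunay neighbor of some deleted site. So,
when a site is deleted, we insert its neighbors afresh.

This is expensive if the deleted site has high degree, and passing to a subset
cannot get rid of high degrees. For example, in every subset of the points
$(i,i^2)$, $1\le i\le n$, the leftmost point is a Delaunay neighbor of all
others. What we can do is make it unpredictable \emph{which} sites have high
degree. In the example it suffices to set aside a prefix of random length. Our
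main technical result is that every set of $k$ sites has a random subset, of
size at least $k/2$, in which each fixed site has expected degree
$O(\log\log k)$. Such a subset can be drawn within the time bound for
constructing one Voronoi diagram.

The outer layer of the structure follows the logarithmic method of Bentley and
Saxe~\cite{bs80}. The ideas of setting aside a fraction of troublesome sites,
treating them recursively, and reinserting the sites affected by a deletion are
due to Chan~\cite{chan10}. Our analysis uses random sampling in the style of
Clarkson and Shor~\cite{cs89}, and all computations with geodesic Voronoi
diagrams are done by the algorithm of Brewer and Wang~\cite{bw26}. What is new
is the random subset, which takes the place of the shallow cuttings.

Section~\ref{sec:overview} describes the structure.
Section~\ref{sec:disks} proves the geometric lemma that we need, and
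Section~\ref{sec:select} uses it to construct the random subset.
Section~\ref{sec:together} analyzes the updates and treats the Euclidean case.

\section{An Overview of the Data Structure}
\label{sec:overview}

We work on a real RAM that can flip biased coins and draw geometrically
distributed integers in constant time. Logarithms are binary, and in asymptotic
bounds they are taken to be at least $1$. We make the usual general position
assumption for the sites present at any one time: no vertex of $P$ is
equidistant from two sites, no point of $\partial P$ from three, and no point
of $P$ from four. A point that is deleted and inserted again counts as a new
site.

For a set $R$ of sites and $s\in R$, the (closed) \emph{Voronoi region} of $s$
is
\[
  V(s,R)=\{x\in P : d(x,s)\le d(x,r)\text{ for all } r\in R\}.
\]
By the triangle inequality, $x\in V(s,R)$ implies $\pi(s,x)\subseteq V(s,R)$. A
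\emph{node} of the Voronoi diagram is a point that lies in three regions, or a
point of $\partial P$ that lies in two. The \emph{Delaunay graph} $\D(R)$ has
an edge $st$ whenever $V(s,R)$ and $V(t,R)$ intersect. This graph is planar,
and there are $O(|R|)$ nodes~\cite{aronov89}. We write $\deg_R(t)$ for the
degree of $t$ in $\D(R)$, and set $\deg_R(t)=0$ if $t\notin R$. The following
two properties are folklore.

\begin{observation}
  \label{obs:delaunay}
  (i) If $st\in\D(R)$ and $s,t\in R'\subseteq R$, then $st\in\D(R')$.
  (ii) If $s\in R$ and $q\in P\setminus V(s,R)$, then $s$ has a neighbor $t$ in
  $\D(R)$ with $d(t,q)<d(s,q)$.
\end{observation}

\begin{proof}
  Regions can only grow when sites are removed, which gives (i). For (ii), let
  $x$ be the last point of $\pi(s,q)$ in $V(s,R)$. As $R$ is finite, some
  region $V(t,R)$ with $t\ne s$ contains points of the path that lie after $x$
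  and arbitrarily close to it. This region is closed, so it contains $x$, and
  $st\in\D(R)$. For any of these points $y$ we have
  $d(t,q)\le d(t,y)+d(y,q)<d(s,y)+d(y,q)=d(s,q)$.
\end{proof}

We preprocess $P$ once, in $O(m)$ time, so that distances can be computed in
$O(\log m)$ time~\cite{gh89} and the following result applies. An
\emph{implicit} Voronoi diagram records the nodes, the sites that define them,
and how they are connected, but not the arcs that make up the edges.

\begin{theorem}[Theorem~1 of Brewer and Wang~\cite{bw26}]
  \label{thm:static}
  After $O(m)$ preprocessing of $P$, the implicit geodesic Voronoi diagram of
  any $k$ additively weighted sites in $P$ can be computed in
  $O(k\log k+k\log^2 m)$ time. In $O(k\log m)$ further time one can build a
  structure that reports a weighted nearest site of a query point in
  $O(\log(k+m))$ time.
\end{theorem}

The implicit diagram has size $O(k)$, and the size of the search structure is
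at most its construction time, $O(k\log m)$.

Our data structure is a collection of \emph{blocks}. A block consists of a set
$W$ of sites, the graph $\D(W)$, and the search structure of
Theorem~\ref{thm:static} for $W$ with zero weights. These never change while
the block exists. A site may occur in several blocks, and $W$ may contain sites
that have been deleted from $S$. Each block \emph{owns} some of its sites, and
we maintain the following invariant.

\begin{quote}
  $(\ast)$ The owned sites are exactly the sites of $S$, and each has one
  owner. If block $W$ owns $s$, then all neighbors of $s$ in $\D(W)$ belong to
  $S$.
\end{quote}

Blocks are created by a procedure $\Build(U)$, where $U\subseteq S$ is a set of
sites that currently have no owner. It calls the randomized procedure
$\Select(U)$ of Section~\ref{sec:select}, which returns a set $W\subseteq U$
with $|W|\ge|U|/2$. It makes $W$ a block that owns all of its sites, and
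continues with $U\setminus W$ until no site is left. The inputs of these calls
to \Select{} have total size at most $2|U|$.

\paragraph{Handling a Query.}
Given $q$, we ask every block for a site nearest to $q$, discard the answers
that have been deleted, and return the closest of the others.

\begin{lemma}
  \label{lem:query}
  If $(\ast)$ holds and $S\neq\emptyset$, this returns a site of $S$ nearest to
  $q$.
\end{lemma}

\begin{proof}
  Let $s$ be a site of $S$ nearest to $q$, and let $W$ be its owner. The
  neighbors of $s$ in $\D(W)$ are in $S$, so none is strictly closer to $q$
  than $s$ is. By Observation~\ref{obs:delaunay}(ii), $q\in V(s,W)$. The site
  $t$ reported by $W$ satisfies $q\in V(t,W)$. Hence $d(t,q)=d(s,q)$, and $t$
  is either $s$ or a neighbor of $s$. In both cases $t\in S$, so $t$ is not
  discarded.
\end{proof}

\paragraph{Handling Updates.}
To insert $s$, we call $\Build(\{s\})$. To delete $t$, we flag it as deleted
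and take it from its owner. In every block $W$ that contains $t$, we then
\emph{evict} those neighbors of $t$ in $\D(W)$ that $W$ owns: they stay in $W$,
but $W$ no longer owns them. When all blocks have been treated, we call
$\Build(\{s\})$ for each evicted site $s$. This restores $(\ast)$.

The \emph{rank} of a block $W$ is $\lfloor\log|W|\rfloor$. Its \emph{age} is
the number of deletions from $S$, whether of sites in $W$ or not, that began
after its creation. To \emph{rebuild} a group of blocks means to destroy them
and call \Build{} on the set of all sites they owned. This preserves $(\ast)$.
At the end of each update we apply the following rules for as long as possible.
The parameter $K=\Theta(\log n\log\log n)$ is fixed in
Section~\ref{sec:together}.

\begin{enumerate}
\item[(R1)] If a block $W$ owns fewer than $|W|/2$ sites, rebuild it.
\item[(R2)] If a block $W$ with $|W|\ge K$ has age at least $|W|/K$, rebuild
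  it.
\item[(R3)] If neither rule applies and $32$ blocks have the same rank, rebuild
  these blocks together.
\end{enumerate}

Afterwards there are $O(\log n)$ blocks, and their sizes sum to at most $2n$.
Rule (R2) is there for the probabilistic analysis. How long a block survives
depends on its own random choices, so the blocks that a deletion meets need not
be typical outputs of \Select. The rule confines each large block to a short
list of deletions that is determined before the block is drawn.

\section{Detecting Neighbors with Disks}
\label{sec:disks}

Let $z\in R$. For each node $v$ in $V(z,R)$, we call the closed geodesic disk
$\{x\in P: d(v,x)\le d(v,z)\}$ a \emph{disk of $z$ in $R$}. We show that these
disks almost exactly determine which sites would be neighbors of $z$ if they
were added to $R$. Let $b_{zu}$ denote the bisector of two sites $z$ and $u$,
that is, the set of points equidistant from them.

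\begin{lemma}[Lemma~3.22 of Aronov~\cite{aronov89}; Lemma~2.3.5 of Aronov et
  al.~\cite{afw93}]
  \label{lem:bisector}
  A bisector is a smooth curve that meets $\partial P$ exactly in its two
  endpoints. At most one point of $P$ is equidistant from three given sites.
\end{lemma}

\begin{lemma}
  \label{lem:arc}
  Let $z$, $u$, and $t$ be distinct sites, and let $f(x)=d(x,t)-d(x,z)$. If
  $f\le0$ somewhere on a closed subarc of $b_{zu}$, then $f\le 0$ at an
  endpoint of that subarc.
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:bisector}, $f$ has at most one zero $y$ on $b_{zu}$. It
  suffices to show that $f$ changes sign there. By general position $y$ is
  interior to $P$. For $s\in\{z,u,t\}$, the function $d(s,\cdot)$ is
  differentiable at $y$, and its gradient $g_s$ is the unit vector along the
  last edge of $\pi(s,y)$. Indeed, on each cell of the shortest path map of $s$
  the function has the form $d(s,a)+\|x-a\|$, and the gradients of adjacent
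  cells agree on their common boundary.

  The three gradients are distinct. Otherwise the last edges of two of the
  paths overlap, and the starting point of the shorter edge lies on both paths.
  That point is equidistant from the two sites, and it is either one of them or
  a vertex of $P$. Both are impossible.

  A tangent vector $w\neq0$ of $b_{zu}$ at $y$ satisfies
  $w\cdot g_z=w\cdot g_u$. Since a line meets the unit circle at most twice,
  $w\cdot g_t\ne w\cdot g_z$. So the derivative of $f$ along $b_{zu}$ does not
  vanish at $y$.
\end{proof}

\begin{lemma}
  \label{lem:disks}
  Let $z\in R$, and let $t\ne z$ be a site, which may or may not belong to $R$.
  \begin{enumerate}
  \item[(i)] If $t$ lies in a disk of $z$ in $R$, then $zt\in\D(R\cup\{t\})$.
  \item[(ii)] If $zt\in\D(R\cup\{t\})$, then $t$ lies in a disk of $z$ in $R$,
    or $z$ is the unique site of $R$ nearest to $t$.
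  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $f(x)=d(x,t)-d(x,z)$. For (i), let $v$ be the center of the disk. Since
  $f(z)>0$ and $f(v)\le0$, the function $f$ has a zero on
  $\pi(z,v)\subseteq V(z,R)$. This zero lies in both $V(z,R\cup\{t\})$ and
  $V(t,R\cup\{t\})$.

  For (ii), let $x$ be a common point of these two regions. The path $\pi(t,x)$
  lies in $V(t,R\cup\{t\})$, so $f\le0$ along it, and it ends in $V(z,R)$.
  Suppose that $z$ is not the unique site of $R$ nearest to $t$. Then the path
  starts in the region of another site of $R$. The regions are closed and the
  path is connected, so it contains a point $y\in V(z,R)\cap V(u,R)$ for some
  $u\ne z$. The component of $V(z,R)\cap V(u,R)$ that contains $y$ is a closed
  subarc of $b_{zu}$ whose endpoints are nodes. One of these endpoints $v$ has
  $f(v)\le0$: this is trivial if $u=t$, and follows from Lemma~\ref{lem:arc}
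  otherwise. The disk of $z$ centered at $v$ contains $t$.
\end{proof}

\section{Selecting the Sites of a Block}
\label{sec:select}

Let $U$ be a set of $k$ sites. If $k=1$, then \Select{} returns $U$, so assume
that $k\ge2$. We grow the set $W$ in $L=O(\log\log k)$ \emph{levels}, each of
which adds a denser random sample of the sites that are still candidates.
Before a level commits to a sample, it draws a random number of test samples.
It uses each of them to discard candidates, with probability roughly
proportional to the degree they would receive. A site can be discarded only
once, and this will bound its expected degree. On the other hand, planarity
ensures that few sites are discarded in total.

Section~\ref{sub:process} defines this process, Section~\ref{sub:degree}
analyzes its output, and Section~\ref{sub:implement} shows how to run it
quickly.

\subsection{The Random Process}
\label{sub:process}

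Let $c_0=0$ and $c_{i+1}=c_i+\lfloor c_i/4\rfloor+1$, and let $L$ be the least
index with $c_L\ge\log k$. Then $1\le L=O(\log\log k)$. Set $p_j=2^{-c_{L-j}}$
for $0\le j\le L$, and
\[
  T_j=\frac{4p_j}{p_{j-1}},\qquad \gamma_j=\frac{1}{56\,L\,T_j}
  \qquad\text{for }1\le j\le L.
\]
It follows directly from these definitions that
\begin{equation}
  \label{eq:params}
  p_0\le\frac1k<p_1<\dots<p_L=1,\qquad
  p_j\le2^{-(L-j)},\qquad
  8\le T_j\le8p_j^{-1/4}.
\end{equation}

The process maintains a set $W\subseteq U$ and a family $\F$ of disks, both
initially empty. The \emph{candidates} are the sites of $U$ that lie in no disk
of $\F$. We denote the set of candidates by $X$; it is not stored explicitly.
For $j=1,\dots,L$, level $j$ repeats the following \emph{round}, with fresh
random choices each time.

\begin{enumerate}
\item With probability $1/T_j$, declare the round \emph{final}. Otherwise it is
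  a \emph{pruning} round.
\item Draw $B\subseteq U$ by including each site independently with probability
  $p_j$. Let $A=B\cap X$.
\item In a final round, add $A$ to $W$ and end the level.
\item In a pruning round, \emph{mark} each site of $A$ independently with
  probability $\gamma_j$. For every marked site $z$, add all disks of $z$ in
  $W\cup A$ to $\F$. The set $W$ does not change.
\end{enumerate}

The number of rounds in level $j$ is geometrically distributed with mean $T_j$.
The set $X$ only shrinks and $W$ only grows; in particular, a site of $W$ stays
in $W$ if it ceases to be a candidate. Let $W^*$ be the set $W$ after level
$L$.

\subsection{Bounding the Size and the Degrees}
\label{sub:degree}

We first study one round of level $j$. Fix $W$ and $X$ as they are at its
start, and write $p=p_j$ and $\gamma=\gamma_j$. For $t\in X$ define the random
set
\[
  N(t)=\bigl\{s\in X\setminus\{t\} : st\in\D(W\cup A\cup\{s,t\})\bigr\}.
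\]
Let $e(t)=\E|N(t)\cap A|$, and let $h(t)$ be the probability that $t$ leaves
$X$ in this round, given that it is a pruning round. For $t\notin X$ we set
$N(t)=\emptyset$ and $e(t)=h(t)=0$. The distribution of $A$, and hence $e(t)$,
is the same for both types of round.

The event $s\in N(t)$ depends neither on whether $s\in A$ nor on whether
$t\in A$. Therefore
\begin{equation}
  \label{eq:symmetry}
  e(t)=p\,\E|N(t)|=\E\bigl[\one_{t\in A}\,|N(t)|\bigr].
\end{equation}
In a pruning round, let $Z$ be the set of marked sites, and let
$Y(t)=|N(t)\cap Z|$. Then $\E Y(t)=\gamma e(t)$.

\begin{lemma}
  \label{lem:loss}
  We have $\sum_{t\in U}h(t)\le7\gamma k$.
\end{lemma}

\begin{proof}
  If $t$ leaves $X$, it lies in a disk of a marked site. By
  Lemma~\ref{lem:disks}(i), either $t$ itself is marked or $Y(t)\ge1$. Hence
  $h(t)\le\gamma+\gamma e(t)$.

  The set $N(t)\cap A$ does not depend on whether $t\in A$, so
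  $p\,e(t)=\E[\one_{t\in A}|N(t)\cap A|]$. For $t\in A$, the number
  $|N(t)\cap A|$ is the degree of $t$ in the subgraph of $\D(W\cup A)$ induced
  by $A$. This subgraph is planar, and thus
  $p\sum_te(t)\le6\,\E|A|\le6pk$.
\end{proof}

\begin{corollary}
  \label{cor:size}
  With probability at least $3/4$ we have $|W^*|\ge k/2$.
\end{corollary}

\begin{proof}
  By Lemma~\ref{lem:loss}, the expected number of sites that ever leave $X$ is
  at most $\sum_jT_j\cdot7\gamma_jk=k/8$. Since $p_L=1$, all other sites belong
  to $W^*$. The claim follows from Markov's inequality.
\end{proof}

The next lemma goes in the other direction: a site with large $e(t)$ is likely
to be discarded.

\begin{lemma}
  \label{lem:hazard}
  Let $N'$ be a fixed set that contains $N(t)$ for every outcome of $A$, and
  let $\mu=p|N'|$. Then
  \[
    e(t)\le1+\gamma\mu+(1/\gamma+\mu)\,h(t).
  \]
\end{lemma}

\begin{proof}
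  We may assume that $e(t)>0$, so $t\in X$. Write $Y=Y(t)$, and let $z\ne z'$
  be sites of $N'$. The event $z\in N(t)\cap Z$ depends on the choices made for
  $z'$ only through whether $z'\in A$. By Observation~\ref{obs:delaunay}(i), if
  it holds with $z'\in A$, then it still holds when $z'$ is removed from $A$.
  Hence
  \[
    \Pr[z\in N(t)\cap Z\text{ and }z'\in Z]\le
    \gamma p\,\Pr[z\in N(t)\cap Z].
  \]
  Summing over $z$ and $z'$ gives $\E[Y(Y-1)]\le\gamma\mu\,\E Y$. By the
  Cauchy--Schwarz inequality,
  \[
    \Pr[Y\ge1]\ge\frac{(\E Y)^2}{\E[Y^2]}\ge\frac{\gamma e(t)}{1+\gamma\mu}.
  \]
  If $Y\ge1$, then by Lemma~\ref{lem:disks}(ii) either $t$ leaves $X$, or $t$
  has a unique nearest site in $W\cup A$ and that site is marked. For every
  outcome of $A$, the second event has probability at most $\gamma$. So
  $\Pr[Y\ge1]\le h(t)+\gamma$, and the lemma follows by rearranging.
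\end{proof}

We now follow a fixed site $t\in U$ through the whole process. For
$1\le j\le L$, let $A_j$ and $N_j$ be the sets $A$ and $N(t)$ in the final
round of level $j$, and let $N_0=U\setminus\{t\}$. Define
\[
  \lambda_j=p_j\,\E|N_j|,\qquad
  \kappa_j=\Pr[t\text{ leaves }X\text{ during level }j].
\]
By~\eqref{eq:params} we have $\lambda_0\le1$. Since $t$ leaves $X$ at most
once, $\sum_{j=1}^L\kappa_j\le1$.

\begin{lemma}
  \label{lem:recurrence}
  For $1\le j\le L$ we have $\lambda_j\le1+64L\kappa_j+\lambda_{j-1}/2$.
\end{lemma}

\begin{proof}
  Write $T=T_j$ and $\gamma=\gamma_j$. Condition on everything that happens
  before level $j$, and let $\lambda$ and $\kappa$ be the conditional versions
  of $\lambda_j$ and $\kappa_j$.

  In every round of level $j$ we have $N(t)\subseteq N_{j-1}$. This is trivial
  for $j=1$. For $j>1$ it follows from Observation~\ref{obs:delaunay}(i),
  because the current $W$ is the set $W\cup A$ of the final round of level
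  $j-1$, and $X$ has not grown. So Lemma~\ref{lem:hazard} applies to every
  round of the level with $\mu=p_j|N_{j-1}|$.

  Let $e_i$ and $h_i$ be the values of $e(t)$ and $h(t)$ at the start of the
  $i$th round of the level, and let both be zero if there is no such round. A
  round is final with probability $1/T$, independently of the past and of its
  own sample. Together with~\eqref{eq:symmetry} this gives
  \[
    \lambda=\frac1T\sum_{i\ge1}\E e_i,\qquad
    \kappa=\Bigl(1-\frac1T\Bigr)\sum_{i\ge1}\E h_i .
  \]
  The expected number of rounds is $T$. Summing Lemma~\ref{lem:hazard} over the
  rounds therefore yields
  \[
    \lambda\le1+\gamma\mu+\frac{1/\gamma+\mu}{T-1}\,\kappa
    \le1+64L\kappa+\frac{2\mu}{T},
  \]
  where we used $\gamma=1/(56LT)$, $T/(T-1)\le8/7$, and $\kappa\le1$. Finally
  we remove the conditioning and substitute
  $\E\mu=(p_j/p_{j-1})\lambda_{j-1}=T\lambda_{j-1}/4$.
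\end{proof}

\begin{lemma}
  \label{lem:degree}
  For every $t\in U$ we have $\E\deg_{W^*}(t)\le262L$.
\end{lemma}

\begin{proof}
  Let $st$ be an edge of $\D(W^*)$, and let $j$ be the first level for which
  $A_j$ contains $s$ or $t$. Each of the two sites enters $W$ in level $j$ or
  later, so both are candidates in the final round of level $j$. In that round
  $W\cup A_j\cup\{s,t\}\subseteq W^*$, and thus $s\in N_j$ by
  Observation~\ref{obs:delaunay}(i). It follows that
  \[
    \deg_{W^*}(t)\le\sum_{j=1}^L
    \bigl(|N_j\cap A_j|+\one_{t\in A_j}|N_j|\bigr).
  \]
  By~\eqref{eq:symmetry}, the right-hand side has expectation $2\Lambda$, where
  $\Lambda=\sum_{j=1}^L\lambda_j$. Summing Lemma~\ref{lem:recurrence} over $j$
  gives $\Lambda\le L+64L+(1+\Lambda)/2$, so $\Lambda\le131L$.
\end{proof}

\subsection{Implementing the Process}
\label{sub:implement}

The number $r_j$ of rounds in level $j$ and the samples $B$ do not depend on
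the geometry, so we draw all of them in advance. By skipping through $U$ in
geometrically distributed steps, we obtain a sample in $O(1+|B|)$ time. Let
$b_j$ be the sum of $1+|B|$ over the rounds of level $j$, and define
\[
  \sigma_j=\sum_{i\le j}b_i,\qquad
  \varphi_j=\sum_{i\le j}r_i\sigma_i,\qquad
  \omega=\sum_{j=1}^Lr_j\varphi_j .
\]
In a round of level $j$ we have $|W\cup B|\le\sigma_j\le\varphi_j$. Such a
round adds $O(\sigma_j)$ disks to $\F$, so $|\F|=O(\varphi_j)$ throughout the
level. Hence the total number of sites and disks handled in all rounds, counted
with multiplicity, is $O(\omega)$.

\begin{lemma}
  \label{lem:work}
  There is an absolute constant $C$ such that $\E\omega\le Ck$.
\end{lemma}

\begin{proof}
  We have $\omega=\sum_{\ell\le i\le j}b_\ell r_ir_j$. Given the numbers of
  rounds, $b_\ell$ has expectation $r_\ell(1+p_\ell k)\le2r_\ell p_\ell k$. A
  geometric variable with mean $T$ has third moment at most $6T^3$. For
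  $\ell\le i\le j$, H\"older's inequality and~\eqref{eq:params} thus give
  $\E[r_\ell r_ir_j]\le6T_\ell T_iT_j=O(p_\ell^{-3/4})$. Therefore
  \[
    \E\omega=O\Bigl(k\sum_{\ell=1}^L(L-\ell+1)^2p_\ell^{1/4}\Bigr)
    =O\Bigl(k\sum_{x\ge0}(x+1)^22^{-x/4}\Bigr)=O(k).\qedhere
  \]
\end{proof}

The procedure $\Select(U)$ performs independent \emph{trials} until one
succeeds. A trial draws the numbers of rounds and the samples, and fails at
once if $\omega>4Ck$. Otherwise it runs the process. It succeeds, and returns
$W^*$, if $|W^*|\ge k/2$.

\begin{theorem}
  \label{thm:select}
  Let $U$ be a set of $k$ sites in the preprocessed polygon $P$. In
  $O(k(\log k+\log^2 m))$ expected time, $\Select(U)$ returns a set
  $W\subseteq U$ with $|W|\ge k/2$, such that $\E\deg_W(t)=O(\log\log k)$ for
  every fixed site $t$.
\end{theorem}

\begin{proof}
  By Corollary~\ref{cor:size}, Lemma~\ref{lem:work}, and Markov's inequality, a
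  trial succeeds with probability at least $1/2$. The output is distributed as
  $W^*$ conditioned on success. Degrees are nonnegative, so this conditioning
  at most doubles the bound of Lemma~\ref{lem:degree}.

  It remains to implement a round. We give the center of each disk in $\F$ a
  weight equal to minus its radius, and build the structure of
  Theorem~\ref{thm:static} for these weighted points from
  scratch.\footnote{Degeneracies among these points can be removed
  symbolically. Enlarging the closed disks infinitesimally, and moving their
  centers by still smaller amounts, does not change which sites they contain.}
  A site lies in a disk of $\F$ if and only if its smallest weighted distance
  is at most zero. So one query and one distance computation for each site of
  $B$ yield $A$. In a pruning round we also compute the implicit Voronoi
  diagram of $W\cup A$, and read off the disks of the marked sites from its
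  nodes. Since $\varphi_j\le\omega=O(k)$, a round of level $j$ takes
  $O(\varphi_j(\log k+\log^2 m))$ time. All rounds of a trial together take
  $O(k(\log k+\log^2 m))$ time, and the expected number of trials is at most
  two.
\end{proof}

\section{Putting Everything Together}
\label{sec:together}

We divide the updates into \emph{phases}. A phase that starts with $n_0$ sites
lasts for $\max\{1,\lfloor n_0/2\rfloor\}$ updates. At its start we destroy all
blocks, call $\Build(S)$, and apply the rules. Let
$H=\lceil\log(2n_0+4)\rceil$, so that $n\le2^H$ and $H=\Theta(\log n)$
throughout the phase. Let $\Delta\ge1$, with $\Delta=\Theta(\log H)$, be an
upper bound on the expected degree in Theorem~\ref{thm:select} for all
$k\le2^H$. We set
\[
  K=80\Delta H .
\]

Consider one phase, or a prefix of one. Let $\nins$ be $n_0$ plus the number of
insertions, let $\ndel$ be the number of deletions, and let $\nev$ be the
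number of evictions. Let $M$ be the sum of $|U|$ over all calls $\Build(U)$.
Only $\nev$ and $M$ are random, and we bound each in terms of the other. We
write $W(s)$ for the owner of $s$.

\begin{observation}
  \label{obs:entropy}
  For $U\ne\emptyset$, right after $\Build(U)$ we have
  $\sum_{s\in U}\log|W(s)|\ge|U|(\log|U|-2)$.
\end{observation}

\begin{proof}
  Let $x_i|U|$ be the size of the $i$th block created. Each block takes at
  least half of the remaining sites, so $\sum_{i'\ge i}x_{i'}\le2^{1-i}$, and
  hence $\sum_i ix_i\le2$. By concavity of the logarithm,
  $\sum_ix_i\log(2^{-i}/x_i)\le\log\sum_i2^{-i}\le0$. So
  $\sum_ix_i\log(1/x_i)\le2$, which is the claim.
\end{proof}

\begin{lemma}
  \label{lem:potential}
  The application of the rules always terminates, and for all random choices
  \[
    M\le10H\nev+O(H\nins+KH\ndel).
  \]
\end{lemma}

\begin{proof}
  We use the potential $\Phi=\sum_s(H-\log|W(s)|)$, where the sum is over the
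  sites that have an owner. It is zero before the first call to \Build{} and
  never negative. Deleting or evicting a site does not increase it. Define the
  \emph{charge} of a call $\Build(U)$ as $|U|$ plus the change in $\Phi$. For a
  rebuild, this change includes the effect of destroying the old blocks. Then
  $M$ is at most the sum of all charges.

  At the start of the phase, and for an inserted or evicted site, the charge is
  at most $1+H\le2H$ per site. These charges sum to at most $2H(\nins+\nev)$.

  Suppose that (R3) is applied to blocks of rank $r$. As (R1) does not apply,
  each of them owns at least $2^{r-1}$ sites, so $|U|\ge2^{r+4}$. The average
  of $\log|W(s)|$ over $U$ is less than $r+1$ before the rebuild, and at least
  $r+2$ after it by Observation~\ref{obs:entropy}. So $\Phi$ drops by at least
  $|U|$, and the charge is at most zero. Rules (R1) and (R2) never apply to a
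  block created during the current update, so this also proves termination.
  Between updates there are therefore at most $31$ blocks of each rank, and at
  most $31(H+1)$ in total.

  Suppose that (R1) or (R2) is applied to a block $W$ that owns the set $U$. If
  $U$ is empty the charge is zero. Otherwise Observation~\ref{obs:entropy}
  bounds it by
  \[
    |U|+|U|\bigl(\log(|W|/|U|)+2\bigr)\le4|W| .
  \]
  In the case of (R1), the block has lost more than $|W|/2$ sites by deletion
  or eviction, so these charges sum to at most $8(\ndel+\nev)$. In the case of
  (R2), $|W|$ is at most $K$ times the age of the block. A deletion increases
  the age of $O(H)$ blocks, so these charges sum to $O(KH\ndel)$. The lemma
  follows since $2H+8\le10H$.
\end{proof}

\begin{lemma}
  \label{lem:evictions}
  We have $\E\nev\le(4\Delta/K)\,\E M+O(K\ndel)$.
\end{lemma}

\begin{proof}
  When a deletion begins there are at most $31$ blocks of each rank. So the
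  blocks with fewer than $K$ sites have total size $O(K)$, and they account for
  $O(K\ndel)$ evictions in all.

  For the other blocks, consider a call $\Select(U)$, and condition on all
  random choices made before it. This fixes $U$ and the position of the call in
  the update sequence. Since that sequence is fixed, it also fixes the sites
  $t_1,t_2,\dots$ removed by the subsequent deletions. If the returned set $W$
  has at least $K$ sites, then by (R2) its block takes part in at most
  $\lceil|W|/K\rceil\le2|U|/K$ deletions. Whenever the block is destroyed, the
  number of sites evicted from it is therefore at most
  \[
    \sum_{i\le2|U|/K}\deg_W(t_i).
  \]
  Neither the range of this sum nor the sites $t_i$ depend on $W$. By
  Theorem~\ref{thm:select}, its conditional expectation is at most
  $2\Delta|U|/K$. We now sum over the first, second, and later calls to
  \Select, counting zero for a call that does not occur. Their inputs have
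  total size at most $2M$, which gives the bound.
\end{proof}

\begin{corollary}
  \label{cor:total}
  We have $\E M=O(H\nins+\Delta H^2\ndel)$.
\end{corollary}

\begin{proof}
  A deletion evicts each site at most once, so $\nev\le2^H\ndel$. By
  Lemma~\ref{lem:potential}, $\E M$ is therefore finite. Since
  $10H\cdot4\Delta/K=1/2$, Lemmas~\ref{lem:potential} and~\ref{lem:evictions}
  give $\E M\le\frac12\E M+O(H\nins+KH\ndel)$.
\end{proof}

\begin{theorem}
  \label{thm:main}
  Let $P$ be a simple polygon with $m$ vertices. After $O(m)$ preprocessing
  time, an initially empty set of sites in $P$ can be maintained in a structure
  of size $O(n\log m+m)$, where $n$ is the current number of sites, that
  answers geodesic nearest neighbor queries in $O(\log n\log(n+m))$ worst-case
  time. For every fixed sequence of updates, an insertion takes
  \[
    O(\log^2 n+\log n\log^2 m)
  \]
  and a deletion takes
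  \[
    O\bigl((\log^3 n+\log^2 n\log^2 m)\log\log n\bigr)
  \]
  expected amortized time.
\end{theorem}

\begin{proof}
  Queries are correct by Lemma~\ref{lem:query}, and spend $O(\log(n+m))$ time
  in each of $O(\log n)$ blocks. By (R1) the sizes of the blocks sum to at most
  $2n$. A block $W$ takes $O(|W|\log m)$ space, and the preprocessed polygon is
  shared by all blocks.

  By Theorems~\ref{thm:static} and~\ref{thm:select}, a call $\Build(U)$ takes
  $O(|U|(\log n+\log^2 m))$ expected time, whatever happened before it. For the
  bookkeeping, each site has a doubly linked list of its occurrences in blocks,
  and the blocks are kept in lists by rank. Each adjacency list of a block is
  scanned by at most one deletion. So these scans, and the destruction of the
  block, can be charged to its construction. Updating the ages and checking
  (R1) and (R2) takes $O(H)$ time per deletion.

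  A phase thus takes $O(\E M\cdot(\log n+\log^2 m)+H\ndel)$ expected time. The
  term $n_0$ in $\nins$ is charged to the $\Omega(n_0)$ updates of the previous
  phase. By Corollary~\ref{cor:total}, an insertion then contributes
  $O(\log n)$ to $\E M$, and a deletion contributes $O(\log^2 n\log\log n)$.
\end{proof}

\paragraph{The Euclidean plane.}
For Euclidean distances we can save another logarithmic factor, because a new
diagram can be derived from old ones in linear time. Assume that no three sites
are collinear and no four are cocircular. We use the following results.

\begin{enumerate}
\item[(T1)] Given the Delaunay triangulation of $k$ points, that of any subset
  can be computed in $O(k)$ expected time~\cite{split02}.
\item[(T2)] Two convex polyhedra in $\R^3$ can be intersected in time linear in
  their total size. In particular, two Voronoi diagrams can be merged in linear
  time~\cite{chazelle92}.
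\item[(T3)] Given a convex polytope in $\R^3$ with $k$ vertices in general
  position, the convex hull of any subset of its vertices can be computed in
  $O(k)$ expected time~\cite{cm11}.
\item[(T4)] A Voronoi diagram of $k$ points can be preprocessed in $O(k)$ time
  for point location in $O(\log k)$ time~\cite{kirkpatrick83}.
\end{enumerate}

We give every unbounded end of a Voronoi edge a node at infinity. If the edge
separates $z$ and $u$, the disk of this node is the closed halfplane that is
bounded by the line through $z$ and $u$ and contains that end. A third site $t$
satisfies $d(x,t)\le d(x,z)$ exactly on a closed half-line of $b_{zu}$, and it
lies only in the halfplane at the infinite end of this half-line. So
Lemma~\ref{lem:arc}, and with it Lemma~\ref{lem:disks}(ii), extends to
unbounded edges. For Lemma~\ref{lem:disks}(i), a site $t$ in the halfplane of a
node at infinity has $d(v,t)\le d(v,z)$ for a point $v$ far enough along the
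edge, and the same proof applies to $v$. Hence Lemma~\ref{lem:query}, the
analysis of the random process, and Corollary~\ref{cor:total} all hold in the
plane.

\begin{lemma}
  \label{lem:linear}
  In the Euclidean plane, given $\D(U)$, we can run $\Select(U)$ in $O(|U|)$
  expected time.
\end{lemma}

\begin{proof}
  We show that a trial takes $O(\omega)$ expected time. Let $U_j$ be the union
  of all samples $B$ of levels $1,\dots,j$. Then $|U_j|\le\sigma_j$ and
  $U_L=U$. By (T1) we compute $\D(U_{L-1}),\dots,\D(U_1)$, each from the one
  before, in $O(\sum_j\sigma_j)=O(\omega)$ expected time. In a round of level
  $j$, we can then extract $\D(B)$ and $\D(W\cup A)$ from $\D(U_j)$ in
  $O(\sigma_j)$ expected time. It remains to compute $A$ and to update $\F$ in
  $O(\varphi_j)$ expected time per round. Sets with a constant number of
  elements are handled by brute force below.

  Lift each site $s$ to $\hat s=(s,\|s\|^2)\in\R^3$. For $R\subseteq U$, let
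  $Q(R)$ be the polytope of all points on or vertically above the convex hull
  of the lifted sites of $R$, cut off by a horizontal plane above all lifted
  sites of $U$. It is obtained from $\D(R)$ in linear time. Apart from the top,
  its facets correspond to the nodes of the Voronoi diagram of $R$, with
  vertical facets for the nodes at infinity. Each facet bounds a halfspace that
  contains $Q(R)$. A site avoids the disk of a node if and only if its lift is
  interior to the corresponding halfspace. We shift the facet planes inward by
  infinitesimal amounts of distinct orders of magnitude, and maintain the
  intersection $\Gamma$ of a large bounding box with the shifted halfspaces of
  all disks in $\F$. Then $\Gamma$ has size $O(\varphi_j)$, no lifted site is
  on its boundary, and $s\in X$ if and only if $\hat s\in\Gamma$.

  To find $A$, we compute $Q(B)\cap\Gamma$ by (T2). The sites of $A$ are those
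  whose vertex of $Q(B)$ is still present in this intersection.

  To update $\Gamma$ in a pruning round, we take the polar of $Q(W\cup A)$ with
  respect to an interior point $o$. The shifts pull the vertices of the polar
  outward, one after another. This triangulates each of its facets as a fan
  from the vertex pulled first, so the perturbed polar can be constructed in
  linear time. By (T3) we compute the convex hull of the vertices that
  correspond to the new disks. Adding $o$ to this hull and taking the polar
  again gives the intersection of the new halfspaces, which we intersect with
  $\Gamma$ by (T2). Each of these steps takes $O(\varphi_j)$ expected time.
\end{proof}

\begin{corollary}
  \label{cor:euclid}
  A set of $n$ sites in the Euclidean plane can be maintained in a structure of
  size $O(n)$ that answers nearest neighbor queries in $O(\log^2 n)$ worst-case
  time. For every fixed sequence of updates starting from the empty set, an
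  insertion takes $O(\log n)$ and a deletion takes $O(\log^2 n\log\log n)$
  expected amortized time.
\end{corollary}

\begin{proof}
  Each block uses the search structure of (T4), which gives the size and the
  query time. By Lemma~\ref{lem:linear}, (T1), and (T4), $\Build(U)$ takes
  $O(|U|)$ expected time once $\D(U)$ is known. In a rebuild, we obtain $\D(U)$
  by extracting the triangulation of the owned sites from each old block with
  (T1), and merging the at most $32$ results with (T2). The expected cost is
  linear in the size of the destroyed blocks, and we charge it to their
  construction. At the start of a phase we compute $\D(S)$ from scratch in
  $O(n_0H)$ time. A phase therefore takes $O(\E M+H\nins+H\ndel)$ expected
  time, and the bounds follow from Corollary~\ref{cor:total} as in the proof of
  Theorem~\ref{thm:main}.
\end{proof}

\end{document}
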